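\documentclass[11pt,letterpaper]{article}

\usepackage{amsfonts, amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\e}{\varepsilon}
\newcommand{\SG}{{\mathcal S}(G)}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{A finitely generated amenable group with no\\ exotic characters or rank functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace*{-12mm}

\begin{abstract}
We construct an infinite, finitely generated, simple, amenable group $G$ whose only extremal characters are the constant one and the regular one. The same dichotomy holds for Sylvester rank functions on the group algebra of $G$ over every field, and every non-trivial unitary representation of $G$ is weakly equivalent to the regular one. In particular, $G$ has no non-trivial invariant random subgroups, and the hyperfinite ${\rm II}_1$ factor is generated by a finitely generated group satisfying operator-algebraic superrigidity.
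\end{abstract}

\section{Introduction}

Let $G$ be a countable group and let $\SG$ be the set of its subgroups, regarded as a closed subset of $\{0,1\}^G$. An \emph{invariant random subgroup} (\emph{IRS}) of $G$ is a Borel probability measure on $\SG$ preserved by conjugation. These measures are exactly the distributions of point stabilizers of probability measure preserving (p.m.p.) actions \cite{AGV}. We call an IRS \emph{trivial} if it is supported on $\{\{1\},G\}$.

Osin \cite{Osi17} showed that if $G$ has a general type action on a hyperbolic space, then each ergodic IRS of $G$ lies in the elliptic radical or is geometrically dense. Consequently, if an acylindrically hyperbolic group has no non-trivial finite normal subgroups, then its p.m.p.\ actions with amenable stabilizers are essentially free. Some restriction on stabilizers is necessary here, since these groups have continuum many ergodic IRSs \cite{BGK}. This leads one to ask which groups act freely without any such restriction. We study a stronger form of this question, in which IRSs are replaced by their two linear analogues.

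\begin{defn}
A \emph{character} of $G$ is a positive definite class function $\tau\colon G\to\mathbb C$ with $\tau(1)=1$. The \emph{regular character} is the indicator function of the identity. We say that $G$ is \emph{character rigid} if every character is a convex combination of the regular character and the constant function $1$.
\end{defn}

\begin{defn}
Let $k$ be a field. A \emph{(Sylvester matrix) rank function} on $kG$ assigns a number $\rk A\ge 0$ to every rectangular matrix $A$ over $kG$. It is required that zero matrices have rank $0$, that $\rk 1=1$, and that
$$
\rk (AA')\le \min\{\rk A,\rk A'\},\qquad
\rk\begin{pmatrix}A&*\\0&A'\end{pmatrix}\ge \rk\begin{pmatrix}A&0\\0&A'\end{pmatrix}=\rk A+\rk A'.
$$
\end{defn}

Rank functions are the usual substitute for characters in positive characteristic; see \cite{Jai} for a survey.

\begin{ex}\label{ex}
\begin{enumerate}
\item[(a)] If $\mu$ is an IRS, then $\tau_\mu(g)=\mu\{H\mid g\in H\}$ is a character.
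\item[(b)] Write a matrix over $kG$ as $A=\sum_g A_g g$, where the $A_g$ are matrices over $k$. The \emph{trivial rank} is $\rk_{\rm triv}A=\rank\sum_g A_g$.
\item[(c)] For a finite set $K\subseteq G$, let $A[K]$ be the block matrix $(A_{xy^{-1}})_{x,y\in K}$. If $G$ is amenable, then $\rank A[K]/|K|$ converges as $K$ becomes more and more left invariant (see \cite{Ele,Jai}). The limit is the \emph{regular rank} $\rk_{\rm reg}A$.
\end{enumerate}
\end{ex}

Our main result is the following. A representation is called non-trivial if its image is not $\{1\}$.

\begin{thm}\label{main}
There exists an infinite, $4$-generated, simple, amenable group $G$ with the following properties.
\begin{enumerate}
\item[(a)] $G$ is character rigid.
\item[(b)] For every field $k$, every rank function on $kG$ is a convex combination of $\rk_{\rm triv}$ and $\rk_{\rm reg}$.
\item[(c)] Every non-trivial unitary representation of $G$ is weakly equivalent to the regular representation.
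\end{enumerate}
\end{thm}

Known character rigid groups include $PSL_n(k)$ for infinite fields $k$ (see \cite{PT}), the simple Higman--Thompson groups \cite{DM}, and the finitely generated groups with two conjugacy classes from \cite{Osi10}. Up to finite quotients and the center, the same holds for $SL_n(\mathbb Z)$, $n\ge3$ \cite{Bek}, which strengthens the theorem of Stuck and Zimmer \cite{SZ} for these lattices. See \cite{Gel} for an overview. The amenable groups on this list, such as $PSL_n(\overline{\mathbb F}_p)$, are locally finite, and we know of no finitely generated amenable example in the literature.

The difficulty is that every continuous action of an amenable group on a compact space has an invariant measure. The finitely generated simple amenable groups of Juschenko--Monod \cite{JM} and Nekrashevych \cite{Nek} are defined by minimal Cantor actions that are not topologically free, so they have non-trivial IRSs and characters. In Theorem \ref{main} all such actions have to be absent.

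\begin{cor}\label{cor1}
All IRSs of the group $G$ from Theorem \ref{main} are trivial. Thus every ergodic p.m.p.\ action of $G$, other than the action on one point, is essentially free. Moreover, every proper subgroup of $G$ has a sequence of conjugates converging to $\{1\}$ in $\SG$.
\end{cor}

There is also a consequence for operator algebras.

\begin{cor}\label{cor2}
Let $G$ be as in Theorem \ref{main} and let $M\ne\mathbb C$ be a finite factor. Every homomorphism $G\to U(M)$ whose image generates $M$ extends to an isomorphism from the group von Neumann algebra of $G$, which is the hyperfinite ${\rm II}_1$ factor, onto $M$. The only non-zero proper closed ideal of $C^*(G)$ is the augmentation ideal.
\end{cor}

Our group has torsion and is not finitely presented. We do not know whether either feature can be removed, although a finitely presented simple amenable group has recently been announced \cite{OAI}.

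The proof has two parts. In Section 2 we give an algebraic condition, involving Hall's universal locally finite group, that implies (a)--(c) for amenable groups. In Sections 3 and 4 we obtain a group satisfying it as the limit of a chain of epimorphisms, starting from a free product of two finite groups.

Several ideas are borrowed. The closest construction is that of telescopes by Kionke and Schesler \cite{KS}. As there, a generator is split into an element of a finite group and a commuting tail, and commutators are used to separate the two. The differences are that each of our alternating groups acts freely at the next level, and that amenability comes from almost invariant measures inserted along the chain, as for the amenable limits of hyperbolic groups in \cite{OOS}. The condition in Section 2 is modelled on the criterion for simplicity of augmentation ideals in \cite{BHPS}. Averaging a character over conjugates is a standard device \cite{Bek,PT}, and Rokhlin towers were used to determine rank functions in \cite{AC}.

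\section{Groups wreathed over Hall's group}

A countable locally finite group $L$ is \emph{universal} if it contains a copy of every finite group and every isomorphism between finite subgroups of $L$ is induced by conjugation in $L$. Hall \cite{Hal} proved that such a group exists, is unique, and is simple.

\begin{defn}\label{dw}
A countable group $G$ is \emph{wreathed over} a universal subgroup $L\le G$ if the following hold.
\begin{enumerate}
\item[(W$_1$)] The normal closure of $L$ is $G$.
\item[(W$_2$)] For every finite $T\subseteq G$ and every $p\in\{2,3\}$, there is $y\in L$ such that the conjugates $y_h=hyh^{-1}$, $h\in T$, form a basis of an elementary abelian subgroup of $L$ of order $p^{|T|}$.
\end{enumerate}
\end{defn}

The aim of this section is to prove the following.

\begin{thm}\label{crit}
Suppose that $G$ is wreathed over $L$. Then $G$ is simple and character rigid, and every non-trivial unitary representation of $G$ weakly contains the regular one. If $G$ is also amenable, then it satisfies (a)--(c) of Theorem \ref{main}.
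\end{thm}

\paragraph{2.1. Idempotents.}
Fix $p\in\{2,3\}$ and a field $k$ containing a primitive $p$th root of unity. A \emph{$p$-space} is a non-trivial finite elementary abelian $p$-subgroup of $L$. For a $p$-space $V$ and a homomorphism $\chi\colon V\to k^*$, put
$$
e_\chi=\frac1{|V|}\sum_{v\in V}\chi(v)^{-1}v .
$$
These idempotents are pairwise orthogonal and sum to $1$. We write $e_V$ for the one corresponding to $\chi=1$. Every automorphism of $V$ is induced by conjugation, so \emph{all $e_\chi$ with $\chi\ne1$ are conjugate under $L$}.

\begin{lem}\label{move}
For every $g\in G\setminus\{1\}$, there are arbitrarily large $p$-spaces $V$ such that $gVg^{-1}$ is a $p$-space that commutes with $V$ and meets it trivially.
\end{lem}

\begin{proof}
Since $G$ is infinite, for every $r$ there are $x_1,\dots,x_r\in G$ such that $T=\{x_1,\dots,x_r,gx_1,\dots,gx_r\}$ has $2r$ elements. Apply (W$_2$) and take $V=\langle y_{x_1},\dots,y_{x_r}\rangle$.
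\end{proof}

We will use some immediate consequences of the axioms of a rank function. It is subadditive and is unchanged by multiplication by invertible matrices. If $e_1,\dots,e_n$ are orthogonal idempotents, then $\rk\sum_i e_iA_ie_i=\sum_i\rk e_iA_ie_i$. Finally, $\rk(Ce)=\rank C\cdot\rk e$ for every matrix $C$ over $k$ and every $e\in kG$.

The next lemma treats rank functions and characters together. Given a rank function on $kG$, put $\|x\|=\rk x$ and $\dim e=\rk e$. Given a character $\tau$ (and $k=\mathbb C$), extend it linearly and put $\|x\|=\tau(x^*x)^{1/2}$ and $\dim e=\tau(e)$. In both cases $\|\cdot\|$ is subadditive and is invariant under left and right multiplication by $G$. Further, $\dim$ is additive and conjugation invariant, and idempotents $e,e'$ that lie in group algebras of $p$-spaces satisfy
$$
\|e\|\le(\dim e)^{1/2},\qquad |\dim e-\dim e'|\le\|e-e'\|.
$$

\begin{lem}\label{idem}
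Put $a_V=\dim e_V$.
\begin{enumerate}
\item[(a)] If $\chi\ne1$, then $\dim e_\chi=(1-a_V)/(|V|-1)$.
\item[(b)] For any $p$-spaces $V,V'$, we have $\|e_V-e_{V'}\|\le4\min\{|V|,|V'|\}^{-1/2}$. In particular, $a_V$ has a limit $a\in[0,1]$ as $|V|\to\infty$.
\item[(c)] For every $g\in G$, we have $\|(g-1)e_V\|\to0$ as $|V|\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) holds because these idempotents are conjugate.

If $V\le V'$, then $e_V-e_{V'}$ is a sum of $|V'|/|V|-1$ idempotents $e_\chi\in kV'$ with $\chi\ne1$. By (a), its dimension is at most $1/|V|$. For arbitrary $V$ and $V'$, put $F=\langle V,V'\rangle$. By universality, the inclusion $F\le L$ extends to an embedding of $F\times(\mathbb Z/p)^r$ for every $r$. Hence there is a $p$-space $V''$, larger than $V$ and $V'$, that commutes with both. Part (b) follows from the chain $V\le VV''\ge V''\le V'V''\ge V'$.

Let $G_0$ be the set of elements satisfying (c). It is a subgroup. By (b), to show that $g\in G_0$ it suffices to check (c) along one sequence of $p$-spaces whose orders tend to infinity. An element of order $p$ in $L$ lies in arbitrarily large $p$-spaces, so it belongs to $G_0$. These elements generate the simple group $L$, whence $L\le G_0$. Now let $g\in G_0$ and $h\in G$. By Lemma \ref{move}, there are arbitrarily large $p$-spaces $V$ for which $hVh^{-1}$ is a $p$-space, and
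$$
\|(hgh^{-1}-1)e_{hVh^{-1}}\|=\|(g-1)e_V\|.
$$
Thus $G_0$ is normal, and $G_0=G$ by (W$_1$).
\end{proof}

\paragraph{2.2. Characters and representations.}
In this subsection $p=2$ and $k=\mathbb C$.

\begin{prop}\label{char}
The group $G$ is simple and character rigid.
\end{prop}

\begin{proof}
Let $g\ne1$ and let $V$ be as in Lemma \ref{move}. Then
$$
V_g=\{vgv^{-1}g^{-1}\mid v\in V\}
$$
is a $2$-space of order $|V|$ contained in the normal closure of $g$. Since $L$ is simple and normally generates $G$, the group $G$ is simple.

Let $\tau$ be a character. For every $u\in V_g$, the element $ug$ is conjugate to $g$. Hence $\tau(g)=\tau(ge_{V_g})$, and the Cauchy--Schwarz inequality gives
$$
|\tau(g)-a_{V_g}|\le\|(g-1)e_{V_g}\|.
$$
Letting $|V|\to\infty$ and using Lemma \ref{idem}, we obtain $\tau(g)=a$. The number $a\in[0,1]$ does not depend on $g$.
\end{proof}

\begin{prop}\label{rep}
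Every non-trivial unitary representation $\pi$ of $G$ weakly contains the regular representation.
\end{prop}

\begin{proof}
Let $T\subseteq G$ be a finite set containing $1$. Take $y$ as in (W$_2$) and put $V=\langle y_h\mid h\in T\rangle$. As $\pi$ is faithful on $G$, we have $\pi(e_\chi)\ne0$ for some $\chi\ne1$, and hence for all $\chi\ne1$. Thus there is a unit vector $\xi$ with $\pi(y)\xi=-\xi$ and $\pi(y_h)\xi=\xi$ for all $h\in T\setminus\{1\}$. For such $h$, the vector $\pi(h^{-1})\xi$ is fixed by $\pi(y)$, so it is orthogonal to $\xi$. Therefore the regular character is a pointwise limit of positive definite functions associated with $\pi$.
\end{proof}

\paragraph{2.3. Rank functions.}
We need the following form of the Ornstein--Weiss theorem \cite{OW}, proved in \cite{CJKMST}. \emph{Let a countable amenable group act essentially freely and measure preservingly on a standard probability space. Then there are finite sets $K_1,\dots,K_n$ in the group, as left invariant as desired, and Borel sets $C_1,\dots,C_n$ such that the sets $xC_i$, $x\in K_i$, partition the space up to measure zero.}

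\begin{prop}\label{rank}
If $G$ is amenable and $k$ is any field, then every rank function on $kG$ has the form $a\rk_{\rm triv}+(1-a)\rk_{\rm reg}$ with $a\in[0,1]$.
\end{prop}

\begin{proof}
Take $p=2$ if ${\rm char}\,k\ne2$, and $p=3$ otherwise. We may assume that $k$ contains a primitive $p$th root of unity. Indeed, if $k'$ is a quadratic extension, then a $k$-basis of $k'$ gives an embedding $k'G\to M_2(kG)$, and $\frac12\rk$ defines a rank function on $k'G$ extending $\rk$. The trivial and regular ranks are unaffected by field extensions.

Let $A=\sum_{g\in F}A_gg$, where $F\subseteq G$ is finite. After adding zero rows or columns, we can assume that $A$ is an $r\times r$ matrix. Fix $\e>0$.

Let $\Omega$ be the space of functions from $G$ to the $p$th roots of unity, with the uniform product measure $\nu$ and the shift action $(g\omega)(h)=\omega(g^{-1}h)$. This action is essentially free, as $G$ is infinite. Choose $K_i$ and $C_i$ as above, so that $\partial K_i=\{x\in K_i\mid Fx\not\subseteq K_i\}$ has at most $\e|K_i|$ elements and
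\begin{equation}\label{fol}
\left|\frac{\rank A[K_i]}{|K_i|}-\rk_{\rm reg}A\right|\le\e .
\end{equation}
Approximate each $C_i$ by a clopen set that avoids the constant function $1$. Then remove from it the points responsible for overlaps between the finitely many translates. In this way we may assume that the sets $xC_i$, $x\in K_i$, are clopen and pairwise disjoint, avoid the constant function $1$, and have total measure at least $1-\e$.

Let $T_0\subseteq G$ be a finite set of coordinates that determines all $C_i$, and let $T$ be any finite set containing $T_0$ and all $K_iT_0$. Take $y$ from (W$_2$), put $V=\langle y_h\mid h\in T\rangle$, and identify each $\chi\colon V\to k^*$ with the function $h\mapsto\chi(y_h)$ on $T$. For a set $C\subseteq\Omega$ depending only on the coordinates in $T$, let $e(C)$ be the sum of the $e_\chi$ with $\chi\in C$. Since $xy_hx^{-1}=y_{xh}$, we have
\begin{equation}\label{equiv}
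xe(C_i)x^{-1}=e(xC_i)\qquad\text{for }x\in K_i .
\end{equation}
By Lemma \ref{idem}(a), $\rk e(C)=b_V\nu(C)$ whenever $C$ avoids the constant function $1$, where $b_V=(1-a_V)|V|/(|V|-1)\le2$. Therefore the idempotents
$$
f=1-e_V-\sum_i\sum_{x\in K_i}e(xC_i),\qquad f'=\sum_i\sum_{x\in\partial K_i}e(xC_i)
$$
have rank at most $2\e$.

Put $\widehat A=\sum_gA_g$ and
$$
A_i=\sum_{x,z\in K_i}A_{xz^{-1}}\,xe(C_i)z^{-1},\qquad A'=\widehat Ae_V+\sum_iA_i .
$$
By (\ref{equiv}), the elements $xe(C_i)z^{-1}$, $x,z\in K_i$, form a system of matrix units. These systems are orthogonal to each other and to $e_V$. Using the row $(xe(C_i))_{x}$ and the column $(e(C_i)z^{-1})_{z}$, each of $A_i$ and $A[K_i]e(C_i)$ can be obtained from the other by left and right multiplication. Hence
\begin{equation}\label{rkA'}
\rk A'=a_V\rk_{\rm triv}A+b_V\sum_i\nu(C_i)\rank A[K_i].
\end{equation}
By (\ref{fol}), the last sum differs from $\rk_{\rm reg}A$ by at most $(r+1)\e$.

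If $z\in K_i\setminus\partial K_i$, then
$$
Ae(zC_i)=\sum_{g\in F}A_g\,gze(C_i)z^{-1}=A_ie(zC_i).
$$
It follows that $A-A'=(A-\widehat A)e_V+Af+(A-\sum_iA_i)f'$, and so
\begin{equation}\label{err}
|\rk A-\rk A'|\le r\sum_{g\in F}\rk((g-1)e_V)+4r\e .
\end{equation}
Now let $T$ grow. By Lemma \ref{idem}, we have $a_V\to a$ and $b_V\to1-a$, and the sum in (\ref{err}) tends to $0$. Since $\e$ is arbitrary, (\ref{rkA'}) and (\ref{err}) prove the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Combine Propositions \ref{char}, \ref{rep} and \ref{rank} with the fact that the regular representation of an amenable group weakly contains every unitary representation.
\end{proof}

\section{Partially commutative wreath products}

Throughout the rest of the paper, $B=\Alt(5)$ and $[x,y]=xyx^{-1}y^{-1}$.

\paragraph{3.1. Admissible data.}
Let $S$ be a finite group, let $P\le S$, and let $D\subseteq S$ satisfy $P\subseteq D=D^{-1}=PDP$. Define $W(S,P,D)$ to be the quotient of $S\ast B$ by the relations
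\begin{equation}\label{rel}
[P,B]=1,\qquad [B,dBd^{-1}]=1\quad\text{for }d\in D\setminus P .
\end{equation}
Killing $B$ gives a retraction onto $S$. For $u\in S$ and $b\in B$, the element $ubu^{-1}$ depends only on $b$ and the coset $uP$. There is a natural map from $W(S,P,D)$ onto the permutational wreath product $B\wr_{S/P}S=W(S,P,S)$.

\begin{defn}\label{adm}
Given $s\in S$, put $E=D\cup PsP\cup Ps^{-1}P$, and call $\eta=|E|/|S|$ the \emph{density} of $(S,P,D,s)$. This quadruple is \emph{admissible} if
\begin{enumerate}
\item[(a)] $S$ is an alternating group of degree at least $5$, and at least half of the pairs in $S\times S$ generate $S$;
\item[(b)] $s\notin D$ and $P\cap sPs^{-1}=\{1\}$;
\item[(c)] $\eta\le1/100$.
\end{enumerate}
\end{defn}

By Dixon's theorem \cite{Dix}, the proportion of generating pairs in $\Alt(N)$ tends to $1$ as $N\to\infty$. Thus (a) holds in all large degrees.

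For the rest of this section, fix an admissible quadruple and put $W=W(S,P,D)$.

\begin{lem}\label{ten}
There are $z_1,\dots,z_{10}\in S$ such that $z_2=sz_1$, the elements $z_1^{-1}z_3$ and $z_1^{-1}z_4$ generate $S$, and
\begin{equation}\label{sep}
z_iz_j^{-1}\notin E\qquad\text{whenever }i\ne j\text{ and }\{i,j\}\ne\{1,2\}.
\end{equation}
\end{lem}

\begin{proof}
Choose $z_1,z_3,\dots,z_{10}$ uniformly and independently, and put $z_2=sz_1$. Since $E=E^{-1}$, condition (\ref{sep}) concerns $44$ unordered pairs, and for each of them it fails with probability $\eta$. Generation fails with probability at most $1/2$. It remains to note that $44/100+1/2<1$.
\end{proof}

We fix these elements. As $s\notin D$, we have $z_iz_j^{-1}\notin D$ for all $i\ne j$.

\paragraph{3.2. The next quadruple.}
The construction depends on two integers $m\ge2$ and $\rho\ge1$. Let $S$ act on $Y=S\times\{1,\dots,m\}$ by left multiplication on the first coordinate. We refer to the sets $S\times\{i\}$ as \emph{layers}. Consider the $5$-tuples
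\begin{align*}
\beta_0&=\big((z_1,1),(z_2,1),(z_3,1),(z_4,1),(z_5,1)\big),\\
\beta_i&=\big((z_6,i),(z_7,i),(z_8,i),(z_9,i+1),(z_{10},i+1)\big),\qquad 1\le i<m,
\end{align*}
and let $X$ be the set of their entries. All entries are distinct, and
\begin{equation}\label{dX}
dX\cap X=\emptyset\qquad\text{for }d\in D\setminus\{1\}.
\end{equation}
In particular, the tuples $x\beta_i$, where $x\in P$ and $0\le i<m$, are pairwise disjoint. For $b\in B$, let $\bar b$ be the permutation of $Y$ that sends the $j$th entry of each tuple $x\beta_i$ to its $b(j)$th entry and fixes all other points.

The group $\overline B=\{\bar b\mid b\in B\}$ commutes with $P$ and has support $\Sigma=PX$. By (\ref{dX}) and the equality $D=PDP$,
\begin{equation}\label{disj}
d\Sigma\cap\Sigma=\emptyset\qquad\text{for }d\in D\setminus P.
\end{equation}
Thus the relations (\ref{rel}) hold, and $W$ acts on $Y$. Since $S$ and $B$ are perfect, we obtain a homomorphism $w\mapsto\bar w$ from $W$ to $\Alt(Y)$. We identify $S$ with its image, which acts freely on $Y$.

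Let $U=(E\{z_1,\dots,z_{10}\})\times\{1,\dots,m\}$. This set is $P$-invariant, and
\begin{equation}\label{U}
|U|\le10\eta|Y|\le|Y|/10,\qquad d\Sigma\subseteq U\quad\text{for }d\in E.
\end{equation}
Let $\Alt(U)$ be the group of even permutations of $Y$ supported in $U$. We define
$$
S'=\Alt(Y),\qquad P'=\Alt(U)P,\qquad D'=P'(S\cup\overline B)^\rho P',\qquad W'=W(S',P',D').
$$
Every element of $P'$ agrees outside $U$ with an element of $P$. As $S$ acts freely, it follows that $S\cap P'=P$.

\begin{lem}\label{next}
Fix $\rho$. For all sufficiently large $m$, there is $s'\in S'$ such that $(S',P',D',s')$ is admissible. The density of this quadruple tends to $0$ as $m\to\infty$.
\end{lem}

\begin{proof}
Put $N=|Y|$. The set $D'$ is a union of at most $(|S|+60)^\rho$ double cosets of $P'$. Hence, for any $s'$,
\begin{equation}\label{sizeD}
|D'\cup P's'P'\cup P's'^{-1}P'|\le c\,(|U|!)^2\le cN^{0.2N},
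\end{equation}
where $c$ does not depend on $m$. This proves the claim about the density. It remains to satisfy part (b) of Definition \ref{adm}.

Let $\mathcal A=\{\sigma\in S'\mid\sigma U\cap U=\emptyset\}$. Then $|\mathcal A|\ge(N-|U|)!/2\ge N^{(0.9-o(1))N}$. Suppose that $\sigma\in\mathcal A$ and $1\ne g\in P'\cap\sigma P'\sigma^{-1}$. Outside $U$, the permutations $g$ and $\sigma^{-1}g\sigma$ agree with some $x\in P$ and $x'\in P$, respectively. On the non-empty set $Y_\sigma=Y\setminus(U\cup\sigma^{-1}U)$, we have
\begin{equation}\label{inter}
\sigma x'=x\sigma .
\end{equation}
If $x'=1$, then $x=1$, and $g$ is supported in $U\cap\sigma U=\emptyset$. Therefore $x'\ne1$.

By (\ref{inter}), the set $Y_\sigma$ is $x'$-invariant. Moreover, $\sigma$ is determined by $x$, $x'$, $Y_\sigma$, its values outside $Y_\sigma$, and its value at one point of each $\langle x'\rangle$-orbit in $Y_\sigma$. The number of these values is at most $2|U|+(N-2|U|)/2\le0.6N$. So there are at most $|P|^22^NN^{0.6N}$ such permutations $\sigma$. By this estimate and (\ref{sizeD}), for large $m$ some $s'\in\mathcal A\setminus D'$ satisfies $P'\cap s'P's'^{-1}=\{1\}$.
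\end{proof}

\begin{lem}\label{fpr}
For every $g\in S'\setminus\{1\}$, the proportion of $t\in S'$ such that $g\in tP't^{-1}$ is at most $11\eta$.
\end{lem}

\begin{proof}
Choose $q\in Y$ with $gq\ne q$. For uniformly random $t$, the pair $(t^{-1}q,t^{-1}gq)$ is a uniformly random pair of distinct points. If $t^{-1}gt\in P'$, then $t^{-1}q\in U$ or $t^{-1}gq\in Pt^{-1}q$. The probability of this is at most $|U|/|Y|+|P|/(|Y|-1)\le10\eta+\eta$.
\end{proof}

\paragraph{3.3. An epimorphism.}
We denote the copy of $B$ in $W'$ by $B'=\{b'\mid b\in B\}$. By (\ref{U}), we have $d\overline Bd^{-1}\le\Alt(U)\le P'$ for all $d\in E$. Also $E=E^{-1}$ and $S\setminus P\subseteq D'\setminus P'$. Thus the following relations hold in $W'$:
\begin{equation}\label{comm}
\begin{gathered}
[d\overline Bd^{-1},B']=[\overline B,dB'd^{-1}]=1\quad\text{for }d\in E,\\
[B',xB'x^{-1}]=1\quad\text{for }x\in S\setminus P .
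\end{gathered}
\end{equation}

\begin{prop}\label{epi}
There is an epimorphism $\phi\colon W\to W'$ such that $\phi(x)=x$ for $x\in S$ and $\phi(b)=\bar b\,b'$ for $b\in B$.
\end{prop}

\begin{proof}
The groups $\overline B$ and $B'$ commute, so $b\mapsto\bar bb'$ is a homomorphism. Both groups commute with $P$. If $d\in D\setminus P$, then (\ref{disj}) and (\ref{comm}) show that each of $\overline B$, $B'$ commutes with each of $d\overline Bd^{-1}$, $dB'd^{-1}$. Hence $\phi$ is well defined.

Let $M=\phi(W)\cap S'$. It suffices to prove that $M=S'$, since then $b'=\bar b^{-1}\phi(b)\in\phi(W)$ for all $b\in B$. We know that $S\le M$. Since $B'$ centralizes $\Alt(U)$ and $\overline B\le\Alt(U)$, conjugating by $\phi(B)$ shows that
\begin{equation}\label{norm}
\overline B\text{ normalizes }M\cap\Alt(U).
\end{equation}

We first find a $3$-cycle in $M$. Take $b=(2\,3\,4)$ and $c=(1\,3\,4)$ in $B$. Applying (\ref{comm}) with $d=x=s$, we obtain
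$$
\phi([b,scs^{-1}])=[\bar b,s\bar cs^{-1}]\in M.
$$
A common point of the supports of $\bar b$ and $s\bar cs^{-1}$ has the form $x(z_i,l)=sx'(z_j,l)$, where $x,x'\in P$, $i\ne1$, and $(z_i,l),(z_j,l)\in X$. Then $z_iz_j^{-1}=x^{-1}sx'\in PsP$. Since $1\notin PsP$, condition (\ref{sep}) forces $i=2$ and $j=1$, and so $l=1$. Now $x=sx's^{-1}$, whence $x=x'=1$. Thus the two supports meet in exactly one point, namely $(z_2,1)$. The commutator is therefore a $3$-cycle on the points
$$
(z_2,1),\qquad \bar b(z_2,1)=(z_3,1),\qquad s\bar cs^{-1}(z_2,1)=(sz_3,1).
$$
The last point lies in $U$. It does not lie in $\Sigma$, because $z_iz_3^{-1}\notin PsP$ for all $i$.

Consider the equivalence relation on $Y$ generated by the supports of the $3$-cycles in $M$. It is $S$-invariant. Moreover, $M$ contains the alternating group of each class, since $3$-cycles whose supports form a connected hypergraph generate the alternating group of their union.

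By (\ref{norm}), we may conjugate the $3$-cycle just found by $\overline B$. This fixes $(sz_3,1)$ and shows that all entries of $\beta_0$ are equivalent. Hence $(xz_1,1)$, $(xz_3,1)$ and $(xz_4,1)$ are equivalent for all $x\in S$. As $z_1^{-1}z_3$ and $z_1^{-1}z_4$ generate $S$, the first layer lies in one class.

Suppose that the $i$th layer lies in one class, where $i<m$. Then $M\cap\Alt(U)$ contains a $3$-cycle on the first three entries of $\beta_i$. By (\ref{norm}), all entries of $\beta_i$ are equivalent. Translating by $S$, we see that the next layer lies in the same class. By induction there is only one class, and $M=S'$.
\end{proof}

We record two more properties of $\phi$.

\begin{lem}\label{nf}
\begin{enumerate}
\item[(a)] Let $w\in W$ be a product of $\ell$ elements of $S\cup B$, at most $r$ of which are taken from $B$. If $\rho\ge2\ell$, then
$$
\phi(w)=\Big(\prod_{j=1}^qu_jb_j'u_j^{-1}\Big)\bar w,
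$$
where $q\le r$, $b_j\in B\setminus\{1\}$, $u_j\in(S\cup\overline B)^\ell$, and $u_i^{-1}u_j\in D'\setminus P'$ for $i\ne j$.
\item[(b)] For every $d\in D$, the subgroup $\phi(dBd^{-1})$ normalizes $\overline B$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), apply $\phi$ letter by letter and move all elements of $S'$ to the right. This gives a product of at most $r$ factors $ub'u^{-1}$ with $u\in(S\cup\overline B)^\ell$, followed by $\bar w$. For any two of these conjugators $u,v$, we have $u^{-1}v\in D'$. Thus factors corresponding to different cosets of $P'$ commute, and factors corresponding to the same coset can be merged.

For (b), write $\phi(dbd^{-1})=(d\bar bd^{-1})(db'd^{-1})$. The second factor centralizes $\overline B$ by (\ref{comm}). The first belongs to $\overline B$ if $d\in P$, and otherwise centralizes $\overline B$ by (\ref{disj}).
\end{proof}

\paragraph{3.4. Almost invariant measures.}
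The group $W'$ need not be amenable. However, for large $\rho$ it satisfies any prescribed finite part of Reiter's condition.

\begin{prop}\label{reiter}
For every finite $F\subseteq W$ and every $\e>0$, there is $\rho_0$ with the following property. For all $\rho\ge\rho_0$ and all $m\ge2$, the group $W'$ carries a finitely supported probability measure $\theta$ such that $\|\phi(f)\theta-\theta\|_1<\e$ for all $f\in F$.
\end{prop}

\begin{proof}
Let $\psi_m$ be the composition of $\phi$ with the natural map $W'\to B\wr_{S'/P'}S'$. It does not depend on $\rho$.

The group $W$ also acts on $S\times\mathbb Z$. To define this action, omit the tuple $\beta_0$, and use for every $i\in\mathbb Z$ the formula that defined $\beta_i$ for $i\ge1$. The relations (\ref{rel}) are verified as before. This action commutes with the shift of the second coordinate, so its image lies in the virtually abelian group $\mathbb Z\wr\Sym(S)$. Let $R_\infty$ be its kernel, and put
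$$
R=R_\infty\cap\bigcap_{m\ge2}\ker\psi_m .
$$

We claim that $R_\infty/R$ is locally finite. Let $H\le R_\infty$ be generated by finitely many words of length at most $\ell$ in $S\cup B$. Each letter changes the second coordinate by at most $1$, and the actions on $Y$ and on $S\times\mathbb Z$ have the same local rule on the layers $2,\dots,m-1$. Hence $H$ fixes the layers $\ell+2,\dots,m-\ell-1$ of $Y$ pointwise. So the order of the image of $H$ in $S'$ is bounded independently of $m$.

The kernel of the map $\psi_m(H)\to S'$ therefore has a bounded number $d$ of generators. It embeds in a direct power of $B$, so its order is at most $|B|^{|B|^d}$. Thus the orders $|\psi_m(H)|$ are bounded. A finitely generated group has only finitely many subgroups of a given finite index, so $H/(H\cap R)$ is finite. The claim follows, and $W/R$ is amenable.

Choose a finitely supported probability measure on $W/R$ that is moved by less than $\e$ by each $f\in F$. Lift it to a measure $\theta_0$ on a finite set $A\subseteq W$ of representatives. Let $\ell$ bound the lengths of all elements of the finite set $R\cap A^{-1}FA$, and put $\rho_0=2\ell+1$.

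If $\rho\ge\rho_0$ and $w\in R\cap A^{-1}FA$, then $\psi_m(w)=1$. In the notation of Lemma \ref{nf}(a), this means that $\bar w=1$ and $q=0$, so $\phi(w)=1$. Consequently, for $f\in F$ and $x,x'\in A$, the equality $fxR=x'R$ implies $\phi(fx)=\phi(x')$. It follows that $\phi(f)$ moves $\theta=\phi_*\theta_0$ by at most as much as $f$ moves the original measure on $W/R$.
\end{proof}

\section{The limit group}

\paragraph{4.1. The construction.}
Let $S_0$ be an alternating group of large degree, let $P_0=D_0=\{1\}$, and let $s_0\ne1$. This quadruple is admissible, and $W_0=W(S_0,P_0,D_0)=S_0\ast B$ is generated by a set $F_0$ of four elements.

Suppose that we have constructed an admissible quadruple $(S_n,P_n,D_n,s_n)$ of density $\eta_n$, together with an epimorphism from $W_0$ to $W_n=W(S_n,P_n,D_n)$. First choose $\rho_n>n$ so large that Proposition \ref{reiter} applies to the image of $F_0$ with $\e=1/(n+1)$. Then choose an \emph{even} number $m_n$ so large that Lemma \ref{next} provides an admissible quadruple $(S_{n+1},P_{n+1},D_{n+1},s_{n+1})$ with $\eta_{n+1}\le1/(n+1)$. Proposition \ref{epi} gives an epimorphism $\phi_n\colon W_n\to W_{n+1}$.

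Let $G$ be the direct limit of
$$
W_0\stackrel{\phi_0}{\longrightarrow}W_1\stackrel{\phi_1}{\longrightarrow}W_2\longrightarrow\cdots .
$$
We write $B_n$ for the copy of $B$ in $W_n$, and $\overline B_n\le S_{n+1}$ for its image under the action on $Y_{n+1}=S_n\times\{1,\dots,m_n\}$. Each $\phi_n$ restricts to the inclusion $S_n\le S_{n+1}$, and $S_n$ is a retract of $W_n$. Hence $L=\bigcup_nS_n$ embeds in $G$.

\begin{lem}\label{basic}
The group $G$ is $4$-generated and amenable. The subgroup $L$ is universal and normally generates $G$.
\end{lem}

\begin{proof}
The image of $F_0$ generates $G$. Pushing forward the measures provided by Proposition \ref{reiter}, we see that $G$ satisfies Reiter's condition.

The group $L$ is locally finite and contains every finite group. Let $\alpha\colon H\to H'$ be an isomorphism between subgroups of $S_n$. The groups $H$ and $H'$ act freely on $S_n$ by left multiplication, with the same number of orbits. So $\alpha$ is induced by conjugation by some $\sigma\in\Sym(S_n)$. The permutation $\sigma\times{\rm id}$ of $Y_{n+1}$ is even because $m_n$ is even, and it induces $\alpha$ in $S_{n+1}$. Thus $L$ is universal.

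Finally, consider the quotient of $G$ by the normal closure of $L$. It is generated by the image of $B_1$. By (\ref{comm}), $B_1$ commutes with $s_0B_1s_0^{-1}$, so this image is abelian. Since $B$ is perfect, the quotient is trivial.
\end{proof}

\paragraph{4.2. Commuting conjugates.}
For $w\in W_0$, let $w_n$ denote the image of $w$ under the composition $W_0\to W_n\to S_n$, where the second map is the retraction. Thus $w_{n+1}$ is the permutation of $Y_{n+1}$ induced by the image of $w$ in $W_n$.

If $w$ is written using at most $r$ letters from $B_0$, then its image in $W_n$ can be written using at most $r$ letters from $B_n$. It therefore has length at most $2r+1$ in $S_n\cup B_n$. Since $\rho_n\to\infty$, Lemma \ref{nf}(a) applies to this image for all large $n$.

\begin{lem}\label{top}
Suppose that $w\in W_0$ has non-trivial image in $G$. Then, for all large $n$, we have $w_n\ne1$, and $w_{n+1}$ agrees with $w_n$ at more than half of the points of $Y_{n+1}$.
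\end{lem}

\begin{proof}
For large $n$, Lemma \ref{nf}(a) expresses the image of $w$ in $W_n$ as $\big(\prod_{j=1}^qu_jb_ju_j^{-1}\big)w_n$, where $q\le r$, $b_j\in B_n\setminus\{1\}$, and $u_i^{-1}u_j\in D_n\setminus P_n$ for $i\ne j$. Hence
$$
w_{n+1}=\Big(\prod_{j=1}^qu_j\bar b_ju_j^{-1}\Big)w_n .
$$
The factors $u_j\bar b_ju_j^{-1}$ are non-trivial and have disjoint supports by (\ref{disj}). By (\ref{U}), these supports cover a proportion at most $10r\eta_n$ of $Y_{n+1}$, which is less than $1/2$ for large $n$. This proves the second claim.

If $w_n\ne1$, then $w_n$ has no fixed points in $Y_{n+1}$, and so $w_{n+1}\ne1$. If $w_n=1$, then $q\ge1$ because $w$ is non-trivial in $G$, and again $w_{n+1}\ne1$.
\end{proof}

\begin{prop}\label{wreathed}
The group $G$ is wreathed over $L$.
\end{prop}

\begin{proof}
In view of Lemma \ref{basic}, we only have to check (W$_2$). Lift the given finite subset of $G$ bijectively to a set $T\subseteq W_0$, and let $F=\{h^{-1}h'\mid h,h'\in T,\ h\ne h'\}$. Take $n$ large.

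By Lemma \ref{top}, $w_n\ne1$ for all $w\in F$. Since $11\eta_{n-1}|F|<1$, Lemma \ref{fpr} gives $t\in S_n$ such that $w_n\notin tP_nt^{-1}$ for all $w\in F$. We claim that also
\begin{equation}\label{notin}
w_{n+1}\notin tP_{n+1}t^{-1}\qquad\text{for all }w\in F.
\end{equation}
Indeed, each element of $tP_{n+1}t^{-1}$ agrees with an element of $tP_nt^{-1}$ on at least nine tenths of $Y_{n+1}$. If (\ref{notin}) failed, then by Lemma \ref{top} the element $w_n$ would agree with an element of $tP_nt^{-1}$ at some point. As $S_n$ acts freely, the two would be equal, contrary to the choice of $t$.

For $h\in T$, put $x_h=h_{n+1}t\in S_{n+1}$. By Lemma \ref{nf}(a), the image of $h$ in $W_{n+1}$ has the form
$$
\Big(\prod_ju_jb_ju_j^{-1}\Big)h_{n+1},\qquad b_j\in B_{n+1}.
$$
The elements $x_h$ and $u_j$ have length in $S_n\cup\overline B_n$ bounded independently of $n$. Since $n$ is large, we conclude using (\ref{notin}) that
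\begin{equation}\label{near}
x_h^{-1}u_j\in D_{n+1},\qquad x_h^{-1}x_{h'}\in D_{n+1}\setminus P_{n+1}\quad\text{for }h\ne h'.
\end{equation}

Let $C=\overline B_{n+1}\le S_{n+2}$. By the first part of (\ref{near}) and Lemma \ref{nf}(b), the image of each factor $u_jb_ju_j^{-1}$ in $W_{n+2}$ normalizes $x_hCx_h^{-1}$. Therefore, in $W_{n+2}$ and hence in $G$,
$$
h\,(tCt^{-1})\,h^{-1}=x_hCx_h^{-1}\le S_{n+2}.
$$
By the second part of (\ref{near}) and (\ref{disj}), the subgroups $x_hCx_h^{-1}$, $h\in T$, have pairwise disjoint supports in $Y_{n+2}$. So they generate their direct product in $L$. Since $C\cong\Alt(5)$, we can take $y$ to be any element of order $p$ in $tCt^{-1}$.
\end{proof}

\paragraph{4.3. Proofs of the main results.}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{basic} and Proposition \ref{wreathed}, the group $G$ is infinite, $4$-generated, amenable, and wreathed over $L$. Apply Theorem \ref{crit}.
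\end{proof}

\begin{rem}
If $G$ were finitely presented, it would coincide with some $W_n$ and would map onto $S_n$. This is impossible for an infinite simple group. On the other hand, Lemma \ref{top} shows that the alternating groups $S_n$, marked by the images of $F_0$, converge to $G$.
\end{rem}

\begin{proof}[Proof of Corollary \ref{cor1}]
It suffices to show that an IRS $\mu$ with $\mu(\{G\})=0$ is concentrated at $\{1\}$. By Theorem \ref{main}(a), the character $\tau_\mu$ from Example \ref{ex} takes a constant value $a\ge0$ on $G\setminus\{1\}$.

Let $G$ act fiberwise on $\int^\oplus\ell^2(G/H)\,d\mu(H)$, and let $\xi$ be the field of indicator functions of the cosets $H$. Then $\langle g\xi,\xi\rangle=\tau_\mu(g)\ge a$ for all $g$. If $a>0$, the vector of least norm in the closed convex hull of $G\xi$ is non-zero and invariant. Hence $H$ has finite index with positive probability. As $G$ is infinite and simple, this contradicts $\mu(\{G\})=0$. So $a=0$, as required. The claim about actions follows by considering the distribution of stabilizers.

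Now let $H$ be a proper subgroup. The point $G$ is isolated in $\SG$ because $G$ is finitely generated, so it does not lie in the closure of the conjugacy class of $H$. By amenability, this closure supports an IRS. Therefore it contains $\{1\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Since $M$ is a factor generated by the image of $G$, its trace gives an extremal character of $G$. This character is not constant, as $M\ne\mathbb C$. By Theorem \ref{main}(a) it is regular, so the homomorphism extends to an isomorphism from the group von Neumann algebra onto $M$. The group $G$ is amenable and all its non-trivial conjugacy classes are infinite, so this algebra is the hyperfinite ${\rm II}_1$ factor \cite{Con}.

Every proper closed ideal of $C^*(G)$ is the kernel of a unitary representation of $G$. If the representation is trivial, the ideal is the augmentation ideal. Otherwise the ideal is zero, by Theorem \ref{main}(c) and amenability.
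\end{proof}

\end{document}
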